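\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\sB{\mathcal{B}}
\newcommand\sC{\mathcal{C}}
\newcommand\sD{\mathcal{D}}
\newcommand\sE{\mathcal{E}}
\newcommand\sK{\mathcal{K}}
\newcommand\sM{\mathcal{M}}
\newcommand\sN{\mathcal{N}}
\newcommand\sP{\mathcal{P}}
\newcommand\sR{\mathcal{R}}
\newcommand\sU{\mathcal{U}}
\newcommand\fg{\mathfrak{g}}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\Om{\Omega}
\newcommand\cov{\nabla}
\newcommand\less{\setminus}
\newcommand\loc{{\mathrm{loc}}}
\newcommand\SU{\operatorname{SU}}
\newcommand\SO{\operatorname{SO}}
\newcommand\dist{\operatorname{dist}}
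\newcommand\tr{\operatorname{tr}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Scal{\operatorname{Scal}}

\begin{document}
\title[The Atiyah--Jones conjecture for uniformly regular instantons]
{The Atiyah--Jones Conjecture for Uniformly Regular Instantons on Riemannian Four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Atiyah and Jones \cite{AJ} conjectured that the moduli space of instantons of large charge on the four-sphere has the same topology, in low degrees, as the space of all connections. The question makes sense on every closed Riemannian four-manifold, and Taubes \cite{TauStable} answered it in the limit of infinite charge. At finite charge the known proofs rest on algebraic descriptions of the moduli space, and so apply only to very special metrics. In this article we give an argument at finite charge which applies to every metric on every closed, oriented four-manifold. It starts from the critical-exponent norms introduced by Taubes and developed by Feehan \cite{Feehan}, in which a Green's operator is controlled by a least eigenvalue. We show that this eigenvalue is the only possible obstruction: the conjecture holds, in the sense of Theorem \ref{thm:Main}, for the instantons at which it is bounded away from zero. When the Weitzenb\"ock curvature on self-dual two-forms is positive, this gives the conjecture for the entire moduli space.

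\subsection{Instanton moduli spaces and the Atiyah--Jones conjecture}
Let $(X,g)$ be a closed, connected, oriented, Riemannian four-manifold and let $E$ be an $\SU(2)$ bundle with $c_2(E)=k$. Write $\sB_k$ for the space of smooth connections on $E$, modulo the gauge transformations which are the identity at a base point. Write $\sM_k\subset\sB_k$ for the subspace of anti-self-dual connections, or \emph{instantons}. The Atiyah--Jones conjecture for $(X,g)$ asserts that, for each $q$, the inclusion $\sM_k\to\sB_k$ is $q$-connected when $k$ is large.

Boyer, Hurtubise, Mann, and Milgram \cite{BHMM} proved this for the round sphere; see \cite{Kirwan,Tian} for other structure groups. Hurtubise and Milgram \cite{HM} treated ruled surfaces and Gasparim \cite{Gasparim} treated rational surfaces. For other algebraic surfaces there are the irreducibility theorems of \cite{GL,OGrady} and the computation of the first two Betti numbers in \cite{Li}. The general problem is discussed in \cite{Cohen} and in \cite[Conjecture 6.1]{BGR}.

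The closest earlier result for general metrics is that of Taubes \cite{TauStable}: a relative homotopy class of $(\sB_k,\sM_k)$ becomes trivial after enough instantons have been glued in. The number needed depends on the class. This yields surjectivity on homotopy groups for large $k$ but not injectivity at any finite $k$. For example, it does not say whether two instantons of the same large charge can be joined by a path of instantons.

\subsection{Statement of results}
Let $\sR=\frac13\Scal-2W^+$, an endomorphism of $\La^+$. For any connection $A$, let $\nu[A]$ be the least eigenvalue of
$$
L_A=\cov_A^*\cov_A+\sR\qquad\text{on }\Om^+(\fg_E).
$$
If $A$ is an instanton, then $L_A=2d_A^+d_A^*$. Thus $\nu[A]>0$ exactly when $A$ is a regular solution, and then $\nu[A]$ is twice the eigenvalue $\nu_2[A]$ of \cite[\S5.2]{Feehan}. For $\nu>0$, the \emph{uniformly regular} instantons
$$
\sM_k(\nu)=\{[A]\in\sM_k:\nu[A]>\nu\}
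$$
form a smooth open subset of $\sM_k$, and these subsets exhaust the regular locus as $\nu\to0$.

\begin{thm}\label{thm:Main}
Let $(X,g)$ be any closed, connected, oriented, Riemannian four-manifold, let $q\ge0$ be an integer, and let $\nu>0$. There are constants $k_0$ and $C$ such that, for $k\ge k_0$ and $0\le i\le q$, every map
$$
(D^i,\partial D^i)\to(\sB_k,\sM_k(\nu))
$$
is homotopic, relative to $\partial D^i$, to a map into $\sM_k(\nu-Ck^{-1/2})$.
\end{thm}

The metric need not be generic, and there is no hypothesis on $\pi_1(X)$ or $b^+(X)$. No instantons are added: the homotopy takes place at the given charge $k$.

\begin{cor}\label{cor:Main}
Fix $q$ and $0<\nu'<\nu$. For all large $k$ the following hold:
\begin{enumerate}
\item The space $\sM_k(\nu)$ is non-empty and lies in a single component of $\sM_k(\nu')$.
\item For $1\le i\le q$ and any base point in $\sM_k(2\nu)$, the image of $\pi_i(\sM_k(\nu))$ in $\pi_i(\sM_k(\nu'))$ maps isomorphically onto $\pi_i(\sB_k)$.
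\item For $i\le q$, the image of $H_i(\sM_k(\nu);\mathbb{Z})$ in $H_i(\sM_k(\nu');\mathbb{Z})$ maps isomorphically onto $H_i(\sB_k;\mathbb{Z})$.
\end{enumerate}
\end{cor}

In particular $\sM_k$ has a distinguished component for large $k$, and the supremum of $\nu[A]$ over all the other components tends to zero as $k\to\infty$. If $\sR$ is positive definite, then $\sM_k(\nu)=\sM_k$ for some $\nu>0$ and all $k$. We therefore obtain the conjecture in its original form.

\begin{thm}\label{thm:Positive}
Suppose that $\frac13\Scal-2W^+$ is positive definite on $X$. Then, for every $q$, the inclusion $\sM_k\to\sB_k$ is $q$-connected for all large $k$.
\end{thm}

\subsection{Outline of the proofs}
In Section \ref{sec:Approx} we show that $\sM_k(\nu)$ is a deformation retract of a space of approximate instantons, with constants independent of $k$. The point is that solving the equation lowers $\nu[A]$ by at most a multiple of $\|F_A^+\|_{L^1}$.

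The main analytic result is that an instanton of large charge can \emph{shed} a concentrated instanton of charge one, through approximate solutions, inside a ball of radius $O(k^{-1/4})$ and away from prescribed obstacles. By blowing up, this reduces to a statement about instantons of infinite energy on $\RR^4$ and $\RR^4\less\{0\}$. In Section \ref{sec:Flat} we prove that these have infinite-dimensional spaces of square-integrable deformations, and that their energy can always be concentrated further. Shedding follows in Section \ref{sec:Shed}.

Sheddings in disjoint regions commute, so they can be performed in families. In Section \ref{sec:Destab} we use this, with the theorem of \cite{BHMM}, to remove one instanton from a null-homotopy. The eigenvalue drops by $O(k^{-1/2})$, and these losses are not summable. To compensate, we show in Section \ref{sec:Raise} that adding a \emph{fixed} number of instantons raises the eigenvalue by an \emph{arbitrarily large} multiple of $k^{-1/2}$. In Section \ref{sec:Stable} we prove a version of Taubes' theorem which controls the eigenvalue, and conclude by downward induction on the charge.

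Several ingredients are borrowed. The Green's operator estimates are those of \cite{TauFrame,TauStable} and \cite[\S5]{Feehan}. Averaging a second variation over the quaternions goes back to \cite{TauStab}; see also \cite{BL}. Reducing $F^+$ with a fine array of instantons is the method of \cite{TauIndef,TauStable,DonApprox}. The effect of such an array on the spectrum is an instance of the homogenization phenomenon of \cite{CM}.

\subsection{Applications and extensions}
The hypothesis of Theorem \ref{thm:Positive} is open in the $C^2$ topology. It holds near the round metric on $S^4$ and near the product metric on $S^1\times S^3$. It also holds near LeBrun's anti-self-dual metrics of positive scalar curvature on $\#n\overline{\mathbb{CP}}{}^2$ \cite{LeBrun}, and for all metrics of positive isotropic curvature. As far as we know, the conjecture had not been established for any open set of metrics.

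For general $(X,g)$ we do not prove the conjecture for the whole of $\sM_k$, since our argument says nothing about instantons whose eigenvalue tends to zero with $k$. The constant $k_0$ comes from compactness arguments and is not effective.

\section{Preliminaries}
Throughout, we fix $q$ and numbers $0<\nu_0<\nu_1$. Unless we say otherwise, constants $c,C$ depend only on these and on $(X,g)$, and never on the charge or the connection. We abbreviate the $L^p$ norm to $\|\cdot\|_p$ and put $\Delta=d^*d$. The \emph{energy} of $A$ in a set is the integral of $|F_A|^2$ over it; for an instanton, $|F_A|^2dV=\tr(F_A\wedge F_A)$. We use Kato's inequality, unique continuation, and Uhlenbeck's regularity, compactness, and removable singularity theorems without comment \cite{DK,FU}. We fix $\eps_1>0$ small enough for the small-energy estimates.

Following \cite[\S4]{Feehan}, set
$$
\|f\|_\sharp=\sup_x\int\frac{|f|}{\dist^2(x,\cdot)}\,dV,\qquad
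\|a\|_{2\sharp}=\big\||a|^2\big\|_\sharp^{1/2}.
$$
These norms are scale invariant on two-forms and one-forms respectively. On $X$ we have $\|f\|_1\le C\|f\|_\sharp\le C\|f\|_3$.

For functions on small concentric balls with $4r\le h$, radial integration gives the Hardy inequalities
\begin{equation}\label{eq:Hardy}
\begin{aligned}
\int_{B_{2r}}\frac{f^2}{|x|^2}&\le C\int_{B_{2r}}|df|^2+\frac{C}{r^2}\int_{B_{2r}\less B_r}f^2,\\
\frac1{r^2}\int_{B_{2r}\less B_r}f^2&\le C\int_{B_h\less B_r}|df|^2+\frac{Cr^2}{h^4}\int_{B_h\less B_r}f^2.
\end{aligned}
\end{equation}

We use the following results about the round sphere.

\begin{thm}\label{thm:Sphere}
The space $\sM_m(S^4)$ is non-empty and connected for $m\ge1$ \cite{TauPath}. The inclusion $\sM_m(S^4)\to\sB_m(S^4)$ is $q$-connected for all $m\ge m_0$, where $m_0\ge1$ depends only on $q$ \cite{BHMM}.
\end{thm}

Our parameter space is a cube $D$ of dimension at most $q$. A \emph{family} is a bundle over $D\times X$ with connections $A_y$ on the slices, continuous in $y\in D$ for the $C^\infty$ topology. Frames at a point of $X$ can be carried along any homotopy of families, and none of our conditions involves the frame at the base point, so we ignore it.

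A \emph{grid} is a subdivision of $D$ into congruent cubes $P$. Let $P^+$ be the part of $D$ in the concentric cube of twice the side. Let $\beta_P:D\to[0,1]$ be continuous, supported in $P^+$, and equal to one near $P$. Distinct cubes $P,P'$ are \emph{adjacent} if $P^+$ meets $P'^+$. Each cube has fewer than $5^q$ neighbors, and we color the cubes with $3^q$ colors so that adjacent cubes have different colors.

\section{Critical-exponent norms and approximate instantons}
\label{sec:Approx}

\subsection{Estimates for the Green's operator}
Let $Q_A(v)=(L_Av,v)_{L^2}$. The next lemma is a form of the estimates in \cite[\S5.1]{Feehan}; what matters is that no norm of $F_A$ enters.

\begin{lem}\label{lem:Green}
Let $A$ be any connection.
\begin{enumerate}
\item If $v$ lies in the span of the eigenvectors of $L_A$ with eigenvalue at most $\La$, then $\|v\|_\infty+\|\cov_Av\|_{2\sharp}\le C_\La\|v\|_2$. This span has dimension at most $C_\La$.
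\item If $\nu[A]\ge\nu_0$ and $L_Au=f$, then
$$
\|u\|_\infty+\|\cov_Au\|_{2\sharp}\le C\|f\|_\sharp,\qquad
\|\cov_Au\|_2^2\le C\|f\|_\sharp\|f\|_1,
$$
and $\int|u||e|\le C\|f\|_1\|e\|_\sharp$ for every function $e$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b=1+\sup|\sR|$ and $S=(L_A+b)^{-1}$. By Kato's inequality, $S$ is dominated by $(\Delta+1)^{-1}$, whose kernel is comparable to $\dist^{-2}$. Hence $S^2$ is uniformly bounded from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$. This gives the supremum bound in (1), and with it the dimension bound. In case (2), the identity
$$
L_A^{-1}=S+bS^2+b^2S^3+b^3S^4+b^4S^2L_A^{-1}S^2
$$
shows that the kernel of $L_A^{-1}$ is bounded by $C\dist^{-2}$. The bounds for $\|u\|_\infty$ and $\int|u||e|$ follow. The gradient bounds in both cases come from integrating
$$
|\cov_Au|^2+\tfrac12(\Delta+1)|u|^2\le|L_Au||u|+C|u|^2
$$
against the kernel of $(\Delta+1)^{-1}$ or against the constant $1$.
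\end{proof}

Put $\bar\nu[A]=\min(\nu[A],\nu_1)$.

\begin{lem}\label{lem:Capacity}
Let $A$ and $A'$ be connections, possibly of different charges.
\begin{enumerate}
\item If they agree outside $n$ balls of radius at most $r$, then $|\bar\nu[A]-\bar\nu[A']|\le C_nr^2$.
\item If $A'=A+J$ outside a finite set, then $|\bar\nu[A]-\bar\nu[A']|\le C\|J\|_2$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry it suffices to bound $\nu[A]$ from above when $\nu[A']\le\nu_1$. We may assume that $r$, or $\|J\|_2$, is small. Let $v$ be a lowest unit eigenvector of $L_{A'}$, so $\|v\|_\infty\le C$. In case (1), take a cutoff $\chi$ vanishing on the balls and use
$Q_A(\chi v)=\nu[A']\|\chi v\|_2^2+\int|d\chi|^2|v|^2$.
In case (2), use $v$ itself as a test section; points have zero capacity.
\end{proof}

\subsection{Retraction onto the moduli space}

\begin{lem}\label{lem:Retract}
There are positive constants $\eps_0,C_0$ with the following property. If $\nu[A]\ge\nu_0$ and $\|F_A^+\|_\sharp<\eps_0$, there is a path $A_t$, $0\le t\le1$, starting at $A$, such that
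$$
F_{A_t}^+=(1-t)F_A^+,\qquad
\bar\nu[A_t]\ge\bar\nu[A]-C_0t\|F_A^+\|_1,\qquad
\|\partial_tA_t\|_2^2\le C\|F_A^+\|_1.
$$
The path depends continuously and equivariantly on $A$, and is constant if $A$ is an instanton.
\end{lem}

\begin{proof}
Set $A_t=A+a$, with $a=2d_A^*u$ and $u=L_A^{-1}f$. By the Weitzenb\"ock formula, the equation to be solved is
$$
f=-tF_A^+-\{F_A^+,u\}-(a\wedge a)^+,
$$
where $\{\cdot,\cdot\}$ is a pointwise bilinear map. By Lemma \ref{lem:Green}, for small $\eps_0$ the right side is a contraction of the ball $\|f\|_\sharp\le2\eps_0$ in the completion of the smooth sections. The resulting $u$ is a continuous weak solution of a diagonal elliptic system with quadratic growth in the gradient. It is therefore smooth, with estimates depending on its modulus of continuity \cite{Giaquinta}, and so depends continuously on $(A,t)$ in $C^\infty$.

Taking $L^1$ norms gives $\|f\|_1\le t\|F_A^+\|_1+C\eps_0\|f\|_1$. Hence
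$$
\|f\|_1\le2t\|F_A^+\|_1,\qquad\|a\|_2^2\le C\|f\|_1.
$$
The same argument, applied to the differentiated equation, bounds $\partial_tA_t$.

Suppose that $\nu[A_t]\le\nu_1$ and let $v$ be a lowest unit eigenvector of $L_{A_t}$. Then
$$
\nu[A]\le Q_A(v)=\nu[A_t]-2(a,j)_{L^2}+\|[a,v]\|_2^2,\qquad
j=\sum_{i=1}^3[v_i,(\cov_{A_t}v)_i],
$$
where the components refer to an orthonormal frame of $\La^+$. The last term is at most $C\|f\|_1$. In $d_{A_t}j$ the second derivatives of $v$ combine to give a curvature term, and only its self-dual part survives in $d_{A_t}^+j$. Thus
$$
|d_{A_t}^+j|\le C(1+|\cov_{A_t}v|^2+|F_A^+|).
$$
Since $a=2d_{A_t}^*u+O(|a||u|)$, integration by parts and Lemma \ref{lem:Green} give
$$
|(a,j)_{L^2}|\le C\int|u|\left(1+|\cov_{A_t}v|^2+|F_A^+|+|a|^2\right)\le C\|f\|_1.
$$
The eigenvalue estimate follows.
\end{proof}

A \emph{level} is a number $\nu\in[\nu_0,\nu_1)$. For each level define the open set
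$$
\sU_k(\nu)=\{[A]\in\sB_k:\|F_A^+\|_\sharp<\eps_0\text{ and }\bar\nu[A]-C_0\|F_A^+\|_1>\nu\}.
$$
By Lemma \ref{lem:Retract}, $\sM_k(\nu)$ is a strong deformation retract of $\sU_k(\nu)$.

\subsection{Particles and stabilization}
Let $U\subset\RR^4$ be bounded, open, and star-shaped about the origin. Let $\sC_m(U)\subset\sB_m(S^4)$ consist of the connections, framed at infinity, whose curvature has compact support in $U$. In a family this support is required to lie in a fixed compact subset. These connections are trivialized outside a compact star-shaped subset of $U$. Let $\sC_m^\eta(U)$ be the subset where $\|F^+\|_\sharp<\eta$ for the Euclidean metric. We call its elements \emph{particles} with \emph{error} less than $\eta$.

\begin{lem}\label{lem:Particles}
After decreasing $\eps_0$, the following hold for $0<\eta\le\eps_0$. The space $\sC_m(U)$ is path connected for all $m$. The space $\sC_m^\eta(U)$ is non-empty and path connected for $m\ge1$. The pair $(\sC_m(U),\sC_m^\eta(U))$ is $q$-connected for $m\ge m_0$.
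\end{lem}

\begin{proof}
We may rescale $U$ into the unit ball. Take a disk in $\sC_m(U)$ with boundary in $\sC_m^\eta(U)$. Since $\sR>0$ on the round sphere, Lemma \ref{lem:Retract} deforms the boundary into $\sM_m(S^4)$, multiplying $F^+$ by $1-t$. Theorem \ref{thm:Sphere} then deforms the disk into $\sM_m(S^4)$.

Cut off this homotopy in the radial gauge on a very small ball about infinity. This leaves the initial disk unchanged and adds an arbitrarily small error. Now dilate the homotopy into $U$, and join the original disk to its image by dilations. This proves the last assertion. The others follow in the same way.
\end{proof}

Given a connection $A$, a particle $J$, and frames of $T_xX$ and $E_x$, we form the \emph{graft} $A\#_\la J$ as follows. First \emph{flatten} $A$ near $x$: multiply its connection form in the radial gauge by a cutoff which vanishes on a ball of radius $O(\la)$ and equals one outside the doubled ball. Then insert the copy of $J$ dilated by $\la$, using normal coordinates.

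The curvature of the flattened connection stays bounded as $\la\to0$. So if $A'$ is obtained by grafting particles $J_i$ at distinct points, then
\begin{equation}\label{eq:Graft}
\begin{gathered}
\|F_{A'}^+\|_\sharp\le\|F_A^+\|_\sharp+\max_i\|F_{J_i}^+\|_\sharp+o(1),\\
\|F_{A'}^+\|_1=\|F_A^+\|_1+o(1),\qquad\bar\nu[A']=\bar\nu[A]+o(1),
\end{gathered}
\end{equation}
uniformly for data in compact families. In particular, a particle of small enough scale can be carried along any arc in $X$.

Sometimes a particle is given by a compactly supported form $J$ on $\RR^4\less\{0\}$ with $|J|\le C/|x|$, and we add it to $A$ in a local trivialization. To make $A+J$ a smooth connection, we cut off $A$ on a much smaller ball about the singular point. This changes $F^+$ in $L^3$, and $\bar\nu$, by arbitrarily little, and we suppress it from the notation. When $J$ has small scale, $A+J$ is joined to a graft, with negligible errors, by enlarging that ball and passing to the radial gauge.

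Let $\sP_k(\nu)$ be the set of homotopy classes of maps $(D,\partial D)\to(\sB_k,\sU_k(\nu))$. For a level $\nu'\le\nu$, say that $\zeta\in\sP_k(\nu)$ \emph{compresses at level $\nu'$} if a representative is homotopic, relative to $\partial D$, to a map into $\sU_k(\nu')$. This depends only on the image of $\zeta$ in $\sP_k(\nu')$.

Each class has a representative with anti-self-dual boundary. Grafting a particle of charge one and small scale onto this representative defines
$$
\sigma:\sP_k(\nu)\to\sP_{k+1}(\nu),
$$
compatibly with lowering the level. By \eqref{eq:Graft} and Lemma \ref{lem:Particles}, $\sigma$ is well defined. Moreover, $\sigma^j\zeta$ is obtained by grafting any particles of positive charges with sum $j$ and errors less than $\eps_0$, at any distinct points.

\section{Deformations of instantons of infinite energy}
\label{sec:Flat}
In this section either $\Om=\RR^4$ and $\varrho=1$, or $\Om=\RR^4\less\{0\}$ and $\varrho=|x|$. An instanton $A$ on $\Om$ is \emph{tame} if $\varrho^2|F_A|$ is bounded.

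Let $G$ be the limit of the Dirichlet Green's operators of $\cov_A^*\cov_A$ on an exhaustion of $\Om$. It is dominated by the Newtonian kernel. The proof of Lemma \ref{lem:Green}, together with interior estimates on balls of radius $c\varrho$, shows that $u=Ge$ satisfies
\begin{equation}\label{eq:FlatGreen}
\begin{gathered}
\|u\|_\infty+\|\cov_Au\|_{2\sharp}\le C\|e\|_\sharp,\qquad
\|\cov_Au\|_2^2\le C\|e\|_\sharp\|e\|_1,\\
\|\varrho\cov_Au\|_\infty\le C(\|e\|_\sharp+\|\varrho^2e\|_\infty).
\end{gathered}
\end{equation}
In this section constants may depend on $\sup\varrho^2|F_A|$.

The operator $\sD=d_A^*\oplus\sqrt2\,d_A^+$ satisfies $\sD\sD^*=\cov_A^*\cov_A$. For a compactly supported one-form $f$, the projection onto the $L^2$ kernel of $\sD$ is $\Pi f=f-\sD^*G\sD f$. The three constant complex structures defined by a basis of $\La^+$ generate an action of the quaternion group $\mathsf Q$, of order eight, on one-forms. This action preserves the kernel of $\sD$ and so commutes with $\Pi$.

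\begin{lem}\label{lem:Deform}
Let $A$ be tame, let $f$ be smooth and compactly supported, and put $b=\Pi f$. For $|t|\le t_0$ there is a path of tame instantons $A+a_t$ with the following properties.
\begin{enumerate}
\item We have $a_t=tb-2t^2d_A^*G(b\wedge b)^++O(t^3)$, both in $C^\infty_\loc$ and in the norm $\|a\|_{2\sharp}+\|a\|_2+\|\varrho a\|_\infty$.
\item There are cutoffs $\chi\in C_c^\infty(\Om)$, equal to one on any given compact set, for which $\sup_t\|F^+_{A+\chi a_t}\|_\sharp$ is arbitrarily small.
\item Let $\Om=\RR^4$. For instantons obeying a fixed curvature bound, $t_0$ is locally uniform and $a_t$ depends continuously on $A$ in $C^\infty_\loc$.
\end{enumerate}
\end{lem}

\begin{proof}
We solve $a=tb-2d_A^*G(a\wedge a)^+$. By \eqref{eq:FlatGreen}, the last term comes from a bounded bilinear map for the norm in (1). The contraction principle and elliptic regularity give (1) and tameness.

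The forms $a_t$ lie in a compact set for this norm and obey scale-invariant derivative bounds. Since $|a_t|^2/\varrho^2$ is integrable, $\varrho|a_t|$ tends to zero at the ends of $\Om$, uniformly in $t$. We have
$$
F^+_{A+\chi a}=(d\chi\wedge a)^++(\chi^2-\chi)(a\wedge a)^+.
$$
Let $\chi$ vary on a dyadic annulus far out on each end. If $\varrho=|x|$, assertion (2) is immediate. If $\varrho=1$ and the annulus has radius $R$, the $L^\sharp$ norm is at most
$$
CR^{-1}\big(\|a\|_\infty+\|a\|_2\sqrt{\log R}\big)+C\big(\|a\|_\infty^2+\|a\|_2^2\big),
$$
with norms taken over the annulus. This tends to zero.

For (3), write $a_t=tf+\sD^*u$. By the Sobolev and Kato inequalities, $u$ is bounded in $L^4$. A harmonic section in $L^4(\RR^4)$ vanishes. Hence any local limit of solutions solves the integral equation for the limiting connection, and it is the unique small solution.
\end{proof}

\begin{lem}\label{lem:Kernel}
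If $A$ is tame and has infinite energy, then $\Pi$ has infinite rank.
\end{lem}

\begin{proof}
Let $T$ be the closure of $\sD^*$ on compactly supported sections. Then $T^*T$ is the sum of four copies of the Friedrichs extension of $\cov_A^*\cov_A$ on $\fg_E$; let $h_t$ be the heat kernel of one copy. For $0\le\chi\le1$ in $C_c^\infty(\Om)$ put
$$
s(t)=\Tr(\chi e^{-tTT^*})-\Tr(\chi e^{-tT^*T}),
$$
where traces are integrals over the diagonal. As $t\to\infty$, $s(t)$ tends to $\Tr(\chi\Pi)$. As $t\to0$ it tends to $\pi^{-2}\int\chi|F_A|^2$, by the local index theorem \cite{BGV}; the interior heat asymptotics do not depend on the self-adjoint extension.

Write $\sD=\sum\gamma_\mu\cov_\mu$, so that $\tr(\gamma_\mu\gamma_\la^*)=4\delta_{\mu\la}$. Integration by parts gives
$$
s'(t)=-\Tr\big([T^*,\chi]Te^{-tT^*T}\big)
=2\int(\Delta\chi)\big(\tr h_t(x,x)-3(4\pi t)^{-2}\big)\,dx,
$$
where we have used $\int\Delta\chi=0$ to insert the last term.

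Let $r(x)$ be the supremum of the radii of balls in $\Om$, centered at $x$, with energy at most $\eps_1$. The last factor in the integrand is $O(t^{-2})$, by domination. For $t\le r(x)^2$ it is $O(r(x)^{-4})$. Indeed, $A$ is uniformly smooth at scale $r(x)$, and the coefficient of $t^{-1}$ in the heat expansion of $\cov_A^*\cov_A$ vanishes on flat space. Integrating in $t$, we obtain
\begin{equation}\label{eq:LocalIndex}
\int\chi|F_A|^2\le\pi^2\operatorname{rank}\Pi+C\int|\Delta\chi|\,r(x)^{-2}\,dx.
\end{equation}

Suppose that the rank is finite. If $\varrho=|x|$, then $r(x)\ge c|x|$. The right side of \eqref{eq:LocalIndex} is then bounded for all cutoffs varying on two dyadic annuli, so the energy is finite.

If $\varrho=1$, let $e(R)$ be the energy in $B_R$. A covering argument shows that, for $s\le R$, the set $\{x\in B_{2R}:r(x)<s\}$ has volume at most $C\min(R^4,s^4e(3R))$. Hence $\int_{B_{2R}}r^{-2}\le CR^2(1+e(3R)^{1/2})$, and \eqref{eq:LocalIndex} yields
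$$
e(R)\le C\big(1+e(3R)^{1/2}\big).
$$
If $e$ were unbounded, $e(3^n)$ would grow doubly exponentially in $n$. This contradicts $e(R)\le CR^4$.
\end{proof}

Let $\phi(x)=\exp(-1/(1-|x|^2))$ for $|x|<1$, extended by zero, and put
$$
m_A(x,r)=\int\phi\big((y-x)/r\big)|F_A|^2(y)\,dy.
$$

\begin{lem}\label{lem:Increase}
Let $A$ be tame, of infinite energy, and suppose that $\bar B(x,1)\subset\Om$. Then there is an $f$ such that $m_{A+a_t}(x,1)>m_A(x,1)$ for some arbitrarily small $t$.
\end{lem}

\begin{proof}
Translate $\phi$ to $x$. For instantons $A$ and $A+a$ we have
\begin{equation}\label{eq:CS}
\big(|F_{A+a}|^2-|F_A|^2\big)dV=d\tr\big(a\wedge(F_A+F_{A+a})-\tfrac13a\wedge a\wedge a\big).
\end{equation}
Expand in $t$ and average over the $\mathsf Q$-orbit of $f$. The linear terms cancel. The contribution of $G(b\wedge b)^+$ also cancels, because $\mathsf Q$ fixes no non-zero vector in $\La^+$. As $d_A^+b=0$ and $d_A^*b=0$, the remaining coefficient of $t^2$ in $m_{A+a_t}(x,1)$ is the average of
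$$
-\int\langle d\phi\wedge b,d_Ab\rangle
=\int\Big(-\tfrac12(\Delta\phi)|b|^2-\sum_{\mu,\la}\partial_\mu\partial_\la\phi\,\langle b_\mu,b_\la\rangle\Big).
$$
The average of $\langle b_\mu,b_\la\rangle$ is $\frac14|b|^2\delta_{\mu\la}$. So the averaged coefficient is $-\frac14\int(\Delta\phi)|b|^2$, and it suffices to make this positive.

There are $r_0<r_1<1$ such that $-\Delta\phi\ge0$ outside $B(x,r_0)$ and $-\Delta\phi\ge c>0$ on $B(x,r_1)\less B(x,r_0)$. By Lemma \ref{lem:Kernel} and unique continuation, the forms $b=\Pi f$ span an infinite-dimensional subspace of $L^2(B(x,r_1))$. By ellipticity, restriction from this subspace to $L^2(B(x,r_0))$ is compact. Hence some $b$ has an arbitrarily small fraction of its norm on the smaller ball.
\end{proof}

\section{Shedding an instanton}
\label{sec:Shed}

\begin{defn}
An instanton $A$ on an open Riemannian four-manifold $\Om$ \emph{sheds with error less than $\eta$} if there is a path of connections, constant outside a compact subset of $\Om$, from $A$ to a graft $A'\#_\la I$. Here $I$ is a particle of charge one and error less than $\eta$, and $A'$ is already flat on the grafting ball, which lies in the compact subset. We require the supremum of $\|F^+\|_\sharp$, over the path and over the grafts $A'\#_{\la'}I$ with $\la'\le\la$, to be less than $\eta$.
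\end{defn}

This property is scale invariant. It is open for $C^\infty_\loc$ convergence of instantons and metrics. Indeed, one first makes a nearby instanton equal to $A$ on the compact set, using a cutoff, and then follows the given path. Moreover, if $A+a_t$ sheds with error less than $\eta$, then so does $A$, by Lemma \ref{lem:Deform}(2).

\begin{prop}\label{prop:FlatShed}
Every non-flat, tame instanton on $\RR^4$ or $\RR^4\less\{0\}$ sheds with arbitrarily small error.
\end{prop}

\begin{proof}
\emph{Finite energy.} Here $A$ extends to an instanton on $S^4$ of charge $m\ge1$. Flatten it near infinity and use Lemma \ref{lem:Particles} to join it to $m$ separate particles of charge one, away from the origin. After gauge transformations, all the connections $A_s$ of this path have the same radial gauges at $0$ and $\infty$. The path $A+\chi(A_s-A)$ then has the required properties, if $\chi$ vanishes on small enough neighborhoods of these two points.

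\emph{Infinite energy on $\RR^4$.} Fix $\eta$, and let $\sN$ be the set of tame instantons on $\RR^4$ which do not shed with error less than $\eta$. It is invariant under translations, dilations, and the deformations of Lemma \ref{lem:Deform}. It is closed under tame local limits. Its non-flat members have infinite energy, and for them we define
$$
\rho(A)=\inf\{r:\sup\nolimits_xm_A(x,r)\ge\eps_2\}\in(0,\infty).
$$
Here $\eps_2$ is so small that $\sup_xm_A(x,1)\le\eps_2$ implies a uniform curvature bound. The set $\sK\subset\sN$ defined by this inequality is then compact modulo gauge. Note that $\sup_xm_A(x,\rho(A))=\eps_2$.

Apply Lemma \ref{lem:Increase} to each $A\in\sK$ with $m_A(0,1)=\eps_2$. By compactness and Lemma \ref{lem:Deform}(3), there is a $\theta>0$ with the following property. Every $A\in\sK$ with $m_A(0,1)>\eps_2-\theta$ has a deformation $A+a\in\sN$ with $\|a\|_2+\|a\|_\infty\le1$ and $m_{A+a}(0,1-\theta)\ge\eps_2$. After translating and rescaling, every non-flat $A\in\sN$ has a non-flat deformation $A+a\in\sN$ with
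$$
\rho(A+a)\le(1-\theta)\rho(A),\qquad\|a\|_2\le\rho(A),\qquad\|a\|_3^3\le\rho(A).
$$

Suppose that $\sN$ has a non-flat member. Iterating gives a sequence $A_j\in\sN$ with $\sum\rho(A_j)<\infty$. Let $\chi$ be any translate of a fixed cutoff which equals one on a unit ball, and put $e_j=\int\chi^2|F_{A_j}|^2$. By \eqref{eq:CS},
$$
|e_{j+1}-e_j|\le C\rho(A_j)\big(1+\sqrt{e_j}+\sqrt{e_{j+1}}\big).
$$
So the energies of the $A_j$ in unit balls are uniformly bounded. Rescale $A_j$ by $\rho(A_j)$ about a point where $m_{A_j}(x,\rho(A_j))\ge\eps_2/2$. A subsequence converges to a non-flat member of $\sK$ of finite energy, which is impossible.

\emph{Infinite energy on $\RR^4\less\{0\}$.} Let $\sN'$ be the corresponding set of tame instantons. The function $|x|^2|F_A|$ is bounded uniformly over $\sN'$. Otherwise, blowing up at points where it is at least half its supremum would give a non-flat member of $\sN$. So $\sN'$ is compact modulo gauge.

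Fix $x$ with $|x|=2$ and maximize $m_A(x,1)$ over $\sN'$. If $\sN'$ has a non-flat member, the maximum is positive, by invariance under rotations and dilations. The maximizer then has infinite energy, contradicting Lemma \ref{lem:Increase}.
\end{proof}

We now return to $X$. For a ball $B$, let $2B$ be the concentric ball of twice the radius.

\begin{prop}\label{prop:Shed}
Given $\eta$, $n$, and $e$, there are positive constants $e'$ and $r_*$ with the following property. Let $r\le r_*$, let $B_1,\dots,B_n$ be balls, and put $\Om=B(x,2r)\less\bigcup\bar B_i$. Suppose that a connection $A$ on $X$ is anti-self-dual on $\Om$, has energy at most $e$ in each $\Om\cap2B_i$, and has energy at least $e'$ in $\Om\cap B(x,r)$. Then $A|_\Om$ sheds with error less than $\eta$.
\end{prop}

\begin{proof}
Take a sequence of counterexamples with $e'\to\infty$ and $r\to0$. Let $d$ be the distance to $X\less\Om$. If $\max d^2|F_A|$ is unbounded, blowing up at a maximum gives a non-flat, tame instanton on $\RR^4$. This contradicts Proposition \ref{prop:FlatShed} and openness. So we may assume that $|F_A|\le Cd^{-2}$ along the sequence.

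Let $B_i=B(x_i,r_i)$ and $\delta=\min_i\dist(\cdot,x_i)$. On $B(x,3r/2)\less\bigcup2B_i$ we have $d\ge\frac12\min(r,\delta)$. After passing to a subsequence there is therefore an index $i$ such that the energy in
$$
V=\Om\cap B(x,r)\cap\{\delta=\dist(\cdot,x_i)\le r/4\}
$$
tends to infinity, while each dyadic annulus about $x_i$ contributes a bounded amount.

Fix $M$. Call such an annulus, of radius $s\le r/4$, \emph{isolated} if $s$ differs by a factor of at least $2^M$ from $r$, from every $r_j$, and from every $\dist(x_i,x_j)$. All but $O(M)$ annuli are isolated, and the isolated ones make up a bounded number of necks. For large $M$, such a neck either lies in some $2B_j$ or is disjoint from every $\bar B_j$. The necks of the first kind carry bounded energy in $\Om$.

If an instanton on a neck has energy less than $\eps_1$ on each dyadic annulus, its total energy is bounded independently of the length. Indeed, the Chern--Simons invariant has a small real lift on each interior sphere, and the energy between two spheres is the difference of these lifts; compare \cite[\S7.3]{DK}. Hence the number of isolated annuli in $\Om$ with energy at least $\eps_1$ tends to infinity. Only boundedly many of these lie in some $2B_j$. Choose one which does not, let $M\to\infty$ slowly, and rescale the chosen annulus to unit size.

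Each $B_j$ now either shrinks to the origin or leaves every compact set. The limit is a non-flat, tame instanton on $\RR^4\less\{0\}$, again contradicting Proposition \ref{prop:FlatShed}.
\end{proof}

\section{Removing an instanton from a null-homotopy}
\label{sec:Destab}

\begin{prop}\label{prop:Destab}
There are constants $C_1,k_1$ with the following property. Let $k\ge k_1$, let $\nu$ be a level with $\nu-C_1k^{-1/2}\ge\nu_0$, and let $\zeta\in\sP_k(\nu)$. If $\sigma\zeta$ compresses at level $\nu$, then $\zeta$ compresses at level $\nu-C_1k^{-1/2}$.
\end{prop}

\begin{proof}
We cancel the extra instanton with a concentrated connection of charge $-1$. We then absorb this defect into a cluster of instantons shed by the family. Let $\eta$ be a small multiple of $\eps_0$, depending only on $q$. A scale $\la$ will be chosen last.

\emph{Step 1: A representative with a defect.}
Let $Z\subset\RR^4$ be the unit ball. A \emph{spike} is a thin open cone with vertex at the origin, truncated at radius $3$. The union of $Z$ with any spikes is star-shaped. Fix a spike $Z_*$ and a particle $I$ of charge one, error less than $\eta$, and energy less than $9\pi^2$, whose curvature is supported in a ball in $Z_*\less\bar Z$. Fix $\bar I\in\sC_{-1}(Z)$, and a path in $\sC_0(Z\cup Z_*)$ from the union of $I$ and $\bar I$ to the trivial connection.

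Take a representative of $\zeta$ with anti-self-dual boundary. Flatten it near a point $p$, changing it only in a small ball $B_0$ about $p$. Call the result $\Gamma$ and its boundary family $\gamma$. We may assume that $\gamma$ has energy less than $1$ in $4B_0$.

For small $s_0$, the graft $\Gamma\#_{s_0}I$ at $p$ represents $\sigma\zeta$. By hypothesis and Lemma \ref{lem:Retract}, it is homotopic relative to the boundary to a family in $\sU_{k+1}(\nu)$ which is anti-self-dual except on a collar. On the collar the family follows the retraction paths of $\gamma\#_{s_0}I$, so it is anti-self-dual outside $B_0$. Along these paths $\|\partial_tA_t\|_2\to0$ as $s_0\to0$, and $\|F^+\|_2$ is bounded. For a fixed cutoff $\chi$ we have
$$
\Big|\frac{d}{dt}\int\chi^2\tr(F\wedge F)\Big|\le C\|d\chi\|_\infty\|\partial_tA_t\|_2\|\chi F\|_2.
$$
So for small $s_0$, the energy in $2B_0$ is bounded on the collar by a universal constant.

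Flatten this new family near $p$, changing it only in a much smaller ball $B'$, so that its energy in $2B'$ is less than $1$. The boundary family is already flat there and does not change. Attach a second collar, consisting of $\gamma\#_sI$ with $s$ decreasing from $s_0$ to $\la$ and then remaining constant. We arrange that, outside $\frac12B'$, this collar does not depend on $\la$. Call the resulting family $\Gamma'$. With the above choices small enough, it satisfies
\begin{equation}\label{eq:Start}
\|F^+\|_\sharp<2\eta,\qquad\|F^+\|_1<k^{-1/2},\qquad\bar\nu>\nu.
\end{equation}

Finally, graft $\bar I$ at $p$ with scale $\la$ onto every member of $\Gamma'$. Attach a third collar on which $I$ and $\bar I$ cancel along the fixed path. We obtain a family $A_y$, $y\in D$, of charge $k$, with boundary $\gamma$. It represents $\zeta$: the graft of $\bar I$ can be made throughout the homotopy from $\Gamma\#_{s_0}I$, and the shrinking and cancellation can be made on all of $\Gamma$.

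\emph{Step 2: Choice of sites.}
Choose a fine grid and a point $y_P$ in each cube $P$, and put $A_P=A_{y_P}$. Let $\mu_P$ be the energy measure of $A_P$ on $X\less B'$. Its total mass is at least $k$. We may assume that the measures of adjacent cubes differ by at most $1$ in total variation. Put $B_P=B_0$ if $P^+$ meets a collar, and $B_P=B'$ otherwise. Then $A_y$ is anti-self-dual outside $B_P$ for $y\in P^+$, and $\mu_P(2B_P)\le C$.

We choose $m_0+1$ sites for each cube, in $3^q(m_0+1)$ stages. At each stage every cube of one color receives one site. At stage $j$, let $B(x,r)$ be a smallest ball of $\mu_P$-measure $e_j$, where $e_j$ is specified below. By covering arguments,
\begin{equation}\label{eq:Site}
\mu_P(B(x,4r))\le Ce_j,\qquad r^4\le Ce_j/k.
\end{equation}
The \emph{site} is $B(x,2r)$, minus $\bar B_P$ and minus the closures of the balls $B(x',2r')$ chosen at earlier stages for $P$ and its neighbors.

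The number of removed balls is bounded in terms of $q$. The measures of their doubles are bounded in terms of $e_1,\dots,e_{j-1}$. We can therefore choose $e_j$, independently of $k$ and of the family, so that Proposition \ref{prop:Shed} applies when $k$ is large. Thus $A_P$ sheds in each of its sites with error less than $\eta$. Distinct sites belonging to equal or adjacent cubes are disjoint.

Each shedding path also serves for $A_y$ with $y\in P^+$. We first move linearly to $A_y+\chi(A_P-A_y)$, where $\chi$ is supported in the site and equals one on the support of the path. We can take $\chi$ to be a product of boundedly many monotone radial functions. Then $\|d\chi\|_\sharp\le C$ however steep $\chi$ is, because the area measure of a sphere has bounded Newtonian potential. So the error of this move is less than $\eta$ for any sufficiently fine grid, regardless of the sites.

\emph{Step 3: Transport.}
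Give each site its own spike. Choose these so that their closures are disjoint from each other and from $\bar Z_*$, away from the origin. Choose an arc from the point where the site sheds its particle to $\la$ times a point of the spike at radius $2$. Inside $B'$ the arc is to follow the axis of the spike. By general position, the arcs belonging to equal or adjacent cubes may be taken disjoint.

For each cube $P$, consider the following process, parametrized by $[0,1]$. In each of its sites, shed a particle, shrink it to a small multiple of $\la$, and carry it along its arc into its spike. Since $P^+$ is contractible, the frames can be chosen so that the particle arrives in a position independent of $y$. We obtain a homotopy of the family by running the process for $P$ up to time $t\beta_P(y)$, for all $P$ at once. The processes do not interfere, because their sites and arcs are disjoint and travelling particles are simply grafted onto the connection they meet.

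At the end of this homotopy, for $y$ near $P$, the $m_0+1$ particles of $P$ rest in their spikes.

\emph{Step 4: Absorbing the defect.}
Triangulate $D$ finely and assign to each vertex $v$ a cube $P(v)$ containing it. We may assume that $\beta_{P(v)}=1$ on the star of $v$. For a simplex $\tau$, let $U_\tau$ be the union of $Z$ with the spikes of the cubes $P(v)$, $v\in\tau$. Include $Z_*$ as well if $\tau$ meets the third collar. Then $U_{\tau'}\subset U_\tau$ whenever $\tau'$ is a face of $\tau$.

Over $\tau$, the connections are trivial near the boundary of $\la U_\tau$. Their restrictions to $\la U_\tau$ define a map $\tau\to\sC_m(U_\tau)$, with $m\ge m_0$, which is independent of $\la$.

We deform these maps by induction over the skeleta, changing the connections over $\tau$ only inside $\la U_\tau$. Suppose that the faces of $\tau$ have been treated. Over a face $\tau'$, the error in $U_{\tau'}$ is then at most $C_q\eta$, and the rest of $U_\tau$ contains boundedly many particles of error less than $\eta$. By Lemma \ref{lem:Particles} we can deform the map on $\tau$, relative to $\partial\tau$, to have error at most $C_q\eta$, with a larger $C_q$. We extend the deformation over the higher simplices by the homotopy extension property. Over $\partial D$ there is no defect and we make no change.

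\emph{Step 5: Estimates.}
All the deformations in Step 4 form a compact family in $\RR^4$. So when $\la$ is small, the difference between $g$ and the Euclidean metric is negligible for them, and \eqref{eq:Graft} applies to the travelling particles.

Each connection of the final family agrees with one satisfying \eqref{eq:Start} outside a bounded number of balls. By \eqref{eq:Site} these balls have radius at most $Ck^{-1/4}$. In them $\|F^+\|_\sharp\le C_q\eta$, and hence $\|F^+\|_1\le Ck^{-1/2}$. By Lemma \ref{lem:Capacity} and the choice of $\eta$, the final family lies in $\sU_k(\nu-C_1k^{-1/2})$. The same is true of the boundary family throughout Step 3. This proves the proposition.
\end{proof}

\section{Raising the least eigenvalue}
\label{sec:Raise}

\subsection{Local models}
We need local modifications whose effect on the eigenvalue is much larger than the $L^1$ norm of their error. A \emph{constant instanton} is an abelian instanton on $\RR^4$ with constant curvature, written in the radial gauge.

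\begin{lem}\label{lem:Model}
Let $A^0$ be a constant instanton and let $\eta>0$. Let $\kappa>0$ be arbitrary if $A^0=0$, and sufficiently small otherwise. There is a path of forms $J_s$, $0<s\le1$, supported in a fixed ball $B_R$, and there are radii $\rho_s\le R$ with $s^2\kappa\le\rho_s^2$, such that:
\begin{enumerate}
\item $|J_s|\le C/|x|$ and $\|J_s\|_2^2\le Cs^2\kappa$;
\item $s^2\kappa\rho_s^{-4}\int_{B_{\rho_s}}|v|^2\le C\int_{B_{\rho_s}}|\cov_{A^0+J_s}v|^2$ for all sections $v$ of $\fg_E$;
\item $\|F^+_{A^0+J_s}\|_\sharp+\|F^+_{A^0+J_s}\|_1\le\eta\kappa$.
\end{enumerate}
The constant $C$ is universal. If $A^0=0$, the $J_s$ are the dilates of a particle of charge four. Otherwise they are smooth and tend to zero with $s$, and the choices are uniform for $|F_{A^0}|$ in a compact subset of $(0,\infty)$.
\end{lem}

\begin{proof}
Suppose that $A^0=0$. Let $\varphi=\sum_{i=1}^5|x-p_i|^{-2}$, where the $p_i$ are the vertices of a regular simplex centered at the origin. The associated Jackiw--Nohl--Rebbi instanton \cite{JNR} has charge four. It is the positive spin connection of the scalar-flat metric $\varphi^2|dx|^2$, and its curvature is given by the trace-free Ricci tensor. This vanishes at the origin, because the symmetry group of the simplex acts irreducibly on $\RR^4$.

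Take the radial gauge at the origin and apply an orientation-preserving inversion. We obtain an instanton $J$ with
\begin{equation}\label{eq:JNR}
|J|\le C|x|^{-1}(1+|x|)^{-3}.
\end{equation}
It is irreducible on every ball. Cutting it off on a dyadic annulus of large radius $R'$ gives a particle with
\begin{equation}\label{eq:JNRError}
\|F^+\|_\sharp\le C/R'^3,\qquad\|F^+\|_1\le C/R'.
\end{equation}
Let $J_s$ be the dilate of this particle by $\rho_s=s\sqrt\kappa$. Then (1) and (3) are clear, and (2) follows from irreducibility.

Now suppose that $A^0\ne0$. After a rotation and a dilation, $\fg_E=\RR\oplus L$, where $L$ has connection form
$$
\tfrac12(z_1d\bar z_1-\bar z_1dz_1)-\tfrac12(z_2d\bar z_2-\bar z_2dz_2)
$$
and curvature $\omega=dz_1\wedge d\bar z_1-dz_2\wedge d\bar z_2$. Consider the $L$-valued form
$$
a=e^{-|z|^2/2}(d\bar z_2+z_1dz_1),\qquad
d_{A^0}a=(z_1z_2-\bar z_1)e^{-|z|^2/2}dz_1\wedge d\bar z_2.
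$$
Its derivative is anti-self-dual. The integral of $a\wedge\bar a$, taken coefficient by coefficient, is a multiple of $\omega$. So, regarding $a$ as $\fg_E$-valued, the form $(a\wedge a)^+$ takes values in the summand $\RR$ and has integral zero. Hence $b=-2d^*\Delta^{-1}(a\wedge a)^+$ is $O(|x|^{-4})$.

Put $t=s\sqrt\kappa$, $\rho_s=1$, and $J_s=\chi_R(ta+t^2b)$, where $\chi_R$ cuts off at radius $R$. Both norms in (3) are at most $C(t^3+te^{-R}+t^2/R)$. So (1) and (3) hold if $\kappa$ is small and then $R$ is large.

If (2) failed, there would be unit sections $v_t$ on $B_1$, with $t\to0$, whose covariant derivatives are $o(t)$ in $L^2$. Then $v_t=w_t+tu_t$, with $w_t$ parallel for $A^0$ and $u_t$ bounded in $L^2_1$. In the limit, $d_{A^0}u+[a,w]=0$ for a non-zero parallel section $w$. Differentiating shows that $d_{A^0}a$ is pointwise proportional to $\omega$, which is false.
\end{proof}

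\subsection{Implanting the models in families}

\begin{prop}\label{prop:Raise}
There is an integer $N$ such that, for every $K>0$, the following holds for all $k\ge k_2(K)$. Let $\nu'\le\nu-(K+1)k^{-1/2}$ be levels. If $\zeta\in\sP_k(\nu)$ compresses at level $\nu'$, then $\sigma^N\zeta$ compresses at level $\nu'+Kk^{-1/2}$.
\end{prop}

\begin{proof}
Represent $\zeta$ by a family $A_y$ in $\sM_k(\nu')$ with boundary in $\sM_k(\nu)$. Put $\ell=k^{-1/4}$. Let $\La$ be a large constant, independent of $K$, to be fixed in Step 3. Let $V_y$ be the span of the eigenvectors of $L_{A_y}$ with eigenvalue at most $\La$.

Choose a fine grid and reference connections $A_P$ as before. Let $V_P$ be the span of the eigenvectors of $L_{A_P}$ with eigenvalue at most $\La+1$. By refining the grid, we can make every unit vector of $V_y$, for $y\in P^+$, as close as we please in $C^1$ to a vector of $V_P$.

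\emph{Step 1: Typical points.}
In this step and the next, constants may depend on $\La$. By Lemma \ref{lem:Green}(1) and the Hardy--Littlewood maximal inequality, all points $x$ outside a set of small measure satisfy
\begin{equation}\label{eq:Typical}
\int_{B(x,r)}\big(k^{-1}|F_{A_P}|^2+|\cov_{A_P}w|^2\big)\le Cr^4
\end{equation}
for all $r$ and all unit vectors $w\in V_P$.

The quadratic forms $w\mapsto|w(x)|^2$ lie in a bounded subset of a space of bounded dimension, and their integral over $X$ is $\|w\|_2^2$. Divide this subset into a bounded number of cells of small diameter, and partition the points satisfying \eqref{eq:Typical} accordingly. Discard the parts of very small measure, and those on which the form is small. We are left with at most $n_0$ sets $X_\alpha$, each of measure at least $c$, such that
\begin{equation}\label{eq:Sample}
\sum_\alpha\inf_{x\in X_\alpha}|w(x)|^2\ge c\|w\|_2^2,\qquad w\in V_P.
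\end{equation}
At each point of each $X_\alpha$, some unit vector $w$ has $|w(x)|\ge c$. With slightly different constants, \eqref{eq:Typical} and \eqref{eq:Sample} also hold for $A_y$ and $V_y$ when $y\in P^+$. We set $N=4\cdot3^qn_0$.

By \eqref{eq:Typical} and the Poincar\'e inequality on dyadic balls,
\begin{equation}\label{eq:Lebesgue}
\int_{B(x,r)}\big||w|-|w(x)|\big|^2\le Cr^6.
\end{equation}
Rescale by $\ell^{-1}$ about points $x\in X_\alpha$ and let $k\to\infty$. By \eqref{eq:Typical}, a subsequence of the connections converges away from a discrete set, which stays a definite distance from the origin. The limit has energy at most $CR^4$ in $B_R$. By \eqref{eq:Typical} and \eqref{eq:Lebesgue}, its adjoint bundle has a non-zero parallel section. So the limit is abelian, and it is a constant instanton by Liouville's theorem.

Consequently, given $R$ and $\tau>0$, the following holds for large $k$ at every $x\in X_\alpha$. In the rescaled ball $B_R$ there are at most $CR^4$ \emph{holes} of radius $\tau$, away from the origin. On their complement there is a gauge in which $|A_y-A^0|\le\tau$ for all $y\in P^+$. Here $A^0$ is a constant instanton, and $|F_{A^0}|$ is within $\tau$ of $\ell^2|F_{A_P}(x)|\le C$.

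\emph{Step 2: The homotopy.}
To \emph{implant} a model at $x$ is to add $\chi J_s$ in this gauge, where $\chi$ vanishes on the holes and equals one outside their doubles. As $\tau\to0$, the resulting $F^+$ approaches that of the model in $L^3(B_R)$, uniformly in $s$. For $s$ bounded away from zero, Lemma \ref{lem:Model}(2) also persists, with twice the constant. This follows by compactness: Kato's inequality bounds a sequence of counterexamples in $L^4$, so no $L^2$ mass is lost in the holes.

Let $K'$ be a large multiple of $K+1$, and let $\eta$ be small compared with $1/K'$. Fix the model with $A^0=0$ and $\kappa=K'$. There is a $b_0>0$ such that it can be implanted, with the accuracy just described, wherever $\ell^2|F_{A_P}(x)|\le b_0$. At the other points we use the models with $A^0\ne0$, with one small value of $\kappa$.

If points of the first kind fill at least half of $X_\alpha$, we choose one of them as a site. Otherwise we choose enough points of the second kind that their constants $\kappa$ have sum between $K'$ and $2K'$. The number of sites for each cube is bounded independently of $k$. Proceeding color by color, we can therefore make the sites of equal or adjacent cubes $2h$-separated, with $h>0$ independent of $k$.

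Represent $\sigma^N\zeta$ by grafting $n_0$ copies of the particle of charge four for each color, at very small scale. The process for a cube $P$ carries particles of its color along arcs to its sites of the first kind. It then runs all the models of $P$ up to $s=1$. As in Section \ref{sec:Destab}, we choose the arcs in general position and run this process up to time $t\beta_P(y)$. By \eqref{eq:Graft}, the resting and travelling particles have a negligible effect on $\bar\nu$ and $\|F^+\|_1$, and we omit them below.

For each $y$, the constants $\kappa$ of the active models have sum at most $CK'$. Taking $\eta$ and $\tau$ small, we obtain throughout the homotopy
\begin{equation}\label{eq:SmallError}
\|F^+\|_\sharp<\eps_0,\qquad C_0\|F^+\|_1<\tfrac12\ell^2.
\end{equation}

\emph{Step 3: The eigenvalue.}
Let $A=A_y$, and let $A'=A+J$ occur in the homotopy. Let $x_j$ be its active sites, let $S_j=B(x_j,R\ell)$ contain the implanted models, and let $\kappa_j$ be their current values of $s^2\kappa$. In this step $C$ is independent of both $\La$ and $K$. We write $o(\ell^2)$ for terms which can be made an arbitrarily small multiple of $\ell^2$, by implanting accurately enough and taking $k$ large.

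Let $v$ be a smooth section with $\|v\|_2=1$ which vanishes near the $x_j$; such sections suffice to compute $\nu[A']$. Write $v=w+z$, with $w\in V_y$ and $z\perp V_y$, and put
$$
\xi=\cov_Az+[J,v]=\cov_{A'}v-\cov_Aw,\qquad\sE=\|\xi\|_2^2+\|z\|_2^2.
$$
Since $w$ and $z$ are orthogonal for both $Q_A$ and the $L^2$ product, and $Q_A(w)\ge\bar\nu[A]\|w\|_2^2$, we have
\begin{equation}\label{eq:Form}
Q_{A'}(v)-\bar\nu[A]\ge\|\xi\|_2^2-C\|z\|_2^2-2\big|(\cov_Aw,[J,v])_{L^2}\big|.
\end{equation}

Put $\psi_j=|v|-|w(x_j)|$. Then $|d\psi_j|\le|\xi|+|\cov_Aw|$ and $|\psi_j|\le|z|+\big||w|-|w(x_j)|\big|$. Also $|d|z||\le|\xi|$ on $B(x_j,h)\less S_j$. Apply the first inequality of \eqref{eq:Hardy} to $\psi_j$ and the second to $|z|$. With \eqref{eq:Typical} and \eqref{eq:Lebesgue}, this gives
\begin{equation}\label{eq:Psi}
\sum_j\int_{S_j}\frac{\psi_j^2}{\dist^2(x_j,\cdot)}\le C\sE+o(\ell^2).
\end{equation}
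At a site where $s$ is bounded away from zero, Lemma \ref{lem:Model}(2) and the bound $\kappa_j\le\rho_s^2$ give
$$
\ell^2\kappa_j|w(x_j)|^2\le C\int_{S_j}\Big(|\cov_{A'}v|^2+\frac{\psi_j^2}{\dist^2(x_j,\cdot)}\Big).
$$
The sites where $s$ is very small contribute $o(\ell^2)$ to the sum of the left sides. Hence
\begin{equation}\label{eq:Gain}
\ell^2\sum_j\kappa_j|w(x_j)|^2\le C\sE+o(\ell^2).
\end{equation}

Lemma \ref{lem:Model}(1), \eqref{eq:Psi}, and \eqref{eq:Gain} now give $\|[J,v]\|_2^2\le C\sE+o(\ell^2)$. The same bound follows for $\|\cov_Az\|_2^2$, and so
$$
\|z\|_2^2\le C\La^{-1}\sE+o(\ell^2).
$$
By \eqref{eq:Typical}, the last term of \eqref{eq:Form} is $O(\ell^2)\|[J,v]\|_2$. We can therefore fix $\La$ so large that
$$
Q_{A'}(v)-\bar\nu[A]\ge\tfrac14\sE-o(\ell^2).
$$

In particular, $\nu[A']\ge\bar\nu[A]-\frac12\ell^2$ throughout the homotopy. At its end, all the models of some cube have reached $s=1$. If $\|w\|_2\ge\frac12$, then \eqref{eq:Sample} and \eqref{eq:Gain} give $\sE\ge c_\La K'\ell^2-o(\ell^2)$. Otherwise $\sE\ge\frac34$. So for a suitable $K'$ we have $\nu[A']\ge\bar\nu[A]+(K+1)\ell^2$ at the end.

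By \eqref{eq:SmallError}, the final family lies in $\sU_{k+N}(\nu'+K\ell^2)$, and so does the boundary family at all times.
\end{proof}

\section{The stable theorem and the proofs of the main results}
\label{sec:Stable}
The following is a version of Taubes' theorem \cite{TauStable} in which the eigenvalue is controlled. In its proof, terms $o(1)$ and $O(\cdot)$ may depend on the given compact family.

\begin{prop}\label{prop:Stable}
For every level $\nu$ and every $\zeta\in\sP_k(\nu)$, there is a $j$ such that $\sigma^j\zeta$ compresses at level $\nu$.
\end{prop}

\begin{proof}
Take a representative $A_y$ with anti-self-dual boundary.

\emph{Step 1: Making $F^+$ small.}
In the singular gauge, the basic instanton of scale $\la$ is $I_\la=\la^2(\la^2+r^2)^{-1}\Theta$. Here $\Theta$ is a Maurer--Cartan form pulled back from $S^3$, and $r(dr\wedge\Theta)^+$ is a constant element of rank three in $\La^+\otimes\mathfrak{su}(2)$. For a fixed monotone radial cutoff $\chi$ and $\la^2=\theta h^4$, it follows that
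$$
F^+_{\chi(r/h)I_\la}=\theta\,b(r/h)\,\omega+O(h^2).
$$
Here $b\ge0$ is a fixed non-zero function and $\omega$ is constant. As the frame varies, $\omega$ ranges over an $\SO(3)$-orbit which spans $\La^+\otimes\mathfrak{su}(2)$ and has mean zero. So we can choose $\omega_1,\dots,\omega_n$ in the orbit with
$$
\sum_\alpha\max(0,-\langle f,\omega_\alpha\rangle)^2\ge c|f|^2\qquad\text{for all }f.
$$

Take a maximal $10nh$-separated set in $X$. Near each of its points $x$, place $n$ disjoint balls of radius $h$, with frames obtained by parallel transport from $x$. In the $\alpha$th ball, in the radial gauge, add $\chi(r/h)I_\la$ with orientation $\omega_\alpha$ and
$$
\la=\sqrt{\theta}\,h^2+\tau,\qquad
\theta=\theta_0\max(0,-\langle F_{A_y}^+(x),\omega_\alpha\rangle).
$$
Here $\theta_0$ is a small universal constant, and $\tau>0$ is chosen after $h$, as small as we please.

The interaction with $A_y$ and the deviation of $g$ from the flat metric contribute $O(\la^2/(\la^2+r^2))+O(h^2)$ to $F^+$. This tends to zero in $L^3(X)$ as $h\to0$. The balls of each type fill a definite fraction of $X$. Expanding $|F^++\theta b\,\omega_\alpha|^3$ in $\theta_0$, we see that the new family satisfies
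$$
\|F^+\|_3^3\le(1-c)\|F_{A_y}^+\|_3^3+o(1),
$$
with $c>0$ independent of the family.

On $\partial D$ we have $\la=\tau$. As $\tau\to0$, the added forms tend to zero in $L^2$ there, and $F^+$ tends to zero in $L^3$. By Lemma \ref{lem:Capacity}(2), the new family represents a stabilization of $\zeta$. Attach the retraction paths of its boundary as a collar; along them $\|F^+\|_3$ decreases. We have again a family with anti-self-dual boundary, and $\sup_y\|F^+\|_3$ has been reduced by a fixed factor. After finitely many repetitions it is as small as we please.

\emph{Step 2: Making the eigenvalue large.}
Take a maximal $h$-separated set. At each of its points add, in the radial gauge, the particle of \eqref{eq:JNRError} dilated by $\rho=sTh^2$, where $0<s\le1$. Call the result $A'=A+J$. We choose $T$ large, then $R'$ large, and then $h$ small. For very small $s$ this family represents a further stabilization.

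By \eqref{eq:JNRError}, the errors of all the particles together have $L^\sharp$ norm at most $C(R'^{-3}+T^2/R')$. By \eqref{eq:JNR}, the remaining errors tend to zero in $L^3$ with $h$. So $\|F_{A'}^+\|_\sharp$ is as small as we please for all $s$.

We claim that $\bar\nu[A']\ge\bar\nu[A]-o(1)$ as $h\to0$, uniformly in $s$ and $y$. Let $v_h$ be unit sections, vanishing near the net, with $Q_{A'}(v_h)$ bounded. By \eqref{eq:Hardy} and Kato's inequality, $[J,v_h]$ is bounded in $L^2$. Its support has measure tending to zero, so it tends weakly to zero. A subsequence of $v_h$ therefore converges in $L^2$ to a unit section $v$, with $\cov_{A'}v_h$ converging weakly to $\cov_Av$. The claim follows by lower semicontinuity. Thus the boundary family stays at level $\nu$ for all $s$.

At $s=1$, apply the Sobolev--Poincar\'e inequality to $|v|$ on the ball $B_h$ about a point of the net. Together with Lemma \ref{lem:Model}(2), it gives
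$$
\frac{\rho^2}{h^4}\int_{B_h}|v|^2\le\frac{C}{\rho^2}\int_{B_\rho}|v|^2+C\int_{B_h}\big|d|v|\big|^2\le C\int_{B_h}|\cov_{A'}v|^2.
$$
These balls cover $X$ with bounded overlap, so $\nu[A']\ge cT^2-C>\nu_1$. Hence the whole family is at level $\nu$ when $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Take $\nu_0=\nu/2$ and $\nu_1=\nu+1$. Let $C_1$ and $N$ be as in Propositions \ref{prop:Destab} and \ref{prop:Raise}, and put
$$
K=2(N+1)C_1,\qquad\nu'=\nu-(K+1)k^{-1/2}.
$$
Let $k$ be so large that $\nu'\ge\nu_0$ and that both propositions apply to all charges at least $k$.

Let $\zeta\in\sP_k(\nu)$ be the class of the given map. By Proposition \ref{prop:Stable}, there is a least $j\ge0$ such that $\sigma^j\zeta$ compresses at level $\nu'$. Suppose that $j\ge1$. By Proposition \ref{prop:Raise}, $\sigma^{j+N}\zeta$ compresses at level $\nu'+K(k+j)^{-1/2}$. Now apply Proposition \ref{prop:Destab} $N+1$ times. The total loss is at most
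$$
(N+1)C_1(k+j-1)^{-1/2}\le K(k+j)^{-1/2}.
$$
So $\sigma^{j-1}\zeta$ compresses at level $\nu'$, contradicting the choice of $j$.

Hence $j=0$, and the given map is homotopic relative to its boundary to a map into $\sU_k(\nu')$. Lemma \ref{lem:Retract} deforms it into $\sM_k(\nu')$ without moving the boundary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Main}]
The cases $i=0,1$ of Theorem \ref{thm:Main} give (1). In (2), surjectivity follows from the theorem at level $2\nu$. Injectivity follows from the theorem at level $\nu$ in dimension $i+1$.

For (3), apply the theorem one skeleton at a time, using finitely many intermediate levels. We find that any map of a finite pair of dimension at most $q+1$ into $(\sB_k,\sM_k(\nu))$ can be deformed into $\sM_k(\nu')$, relative to the subcomplex. Hence the map
$$
H_i(\sB_k,\sM_k(\nu))\to H_i(\sB_k,\sM_k(\nu'))
$$
vanishes for $i\le q+1$. The same holds for the levels $2\nu$ and $\nu$. The exact sequences of these pairs give (3).
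\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Positive}]
Choose $\nu>0$ smaller than every eigenvalue of $\sR$ on $X$. Then $\sM_k(\nu)=\sM_k$ for all $k$, and Theorem \ref{thm:Main} says that the pair $(\sB_k,\sM_k)$ is $q$-connected for $k\ge k_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJ}
M. F. Atiyah and J. D. S. Jones, {\em Topological aspects of Yang--Mills theory}, Comm. Math. Phys. {\bf 61} (1978) 97--118.

\bibitem{BGR}
E. Ballico, E. Gasparim, and F. Rubilar, {\em 25 open questions about vector bundles and their moduli}, \texttt{arXiv:2106.06434}.

\bibitem{BGV}
N. Berline, E. Getzler, and M. Vergne, {\em Heat Kernels and Dirac Operators}, Springer, Berlin, 1992.

\bibitem{BL}
J.-P. Bourguignon and H. B. Lawson, {\em Stability and isolation phenomena for Yang--Mills fields}, Comm. Math. Phys. {\bf 79} (1981) 189--230.

\bibitem{BHMM}
C. P. Boyer, J. C. Hurtubise, B. M. Mann, and R. J. Milgram, {\em The topology of instanton moduli spaces. I: The Atiyah--Jones conjecture}, Ann. of Math. {\bf 137} (1993) 561--609.

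\bibitem{CM}
D. Cioranescu and F. Murat, {\em A strange term coming from nowhere}, in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, Boston, 1997, 45--93.

\bibitem{Cohen}
R. L. Cohen, {\em Stability phenomena in the topology of moduli spaces}, \texttt{arXiv:0908.1938}.

\bibitem{DonApprox}
S. K. Donaldson, {\em The approximation of instantons}, Geom. Funct. Anal. {\bf 3} (1993) 179--200.

\bibitem{DK}
S. K. Donaldson and P. B. Kronheimer, {\em The Geometry of Four-Manifolds}, Oxford University Press, Oxford, 1990.

\bibitem{Feehan}
P. M. N. Feehan, {\em Critical-exponent Sobolev norms and the slice theorem for the quotient space of connections}, Pacific J. Math. {\bf 200} (2001) 71--118; \texttt{dg-ga/9711004}.

\bibitem{FU}
D. Freed and K. K. Uhlenbeck, {\em Instantons and Four-Manifolds}, 2nd ed., Springer, New York, 1991.

\bibitem{Gasparim}
E. Gasparim, {\em The Atiyah--Jones conjecture for rational surfaces}, Adv. Math. {\bf 218} (2008) 1027--1050.

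\bibitem{Giaquinta}
M. Giaquinta, {\em Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, Princeton, NJ, 1983.

\bibitem{GL}
D. Gieseker and J. Li, {\em Irreducibility of moduli of rank-2 vector bundles on algebraic surfaces}, J. Differential Geom. {\bf 40} (1994) 23--104.

\bibitem{HM}
J. C. Hurtubise and R. J. Milgram, {\em The Atiyah--Jones conjecture for ruled surfaces}, J. Reine Angew. Math. {\bf 466} (1995) 111--143.

\bibitem{JNR}
R. Jackiw, C. Nohl, and C. Rebbi, {\em Conformal properties of pseudoparticle configurations}, Phys. Rev. D {\bf 15} (1977) 1642--1646.

\bibitem{Kirwan}
F. Kirwan, {\em Geometric invariant theory and the Atiyah--Jones conjecture}, in The Sophus Lie Memorial Conference (Oslo, 1992), Scandinavian University Press, Oslo, 1994.

\bibitem{LeBrun}
C. LeBrun, {\em Explicit self-dual metrics on $\mathbb{CP}_2\#\cdots\#\mathbb{CP}_2$}, J. Differential Geom. {\bf 34} (1991) 223--253.

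\bibitem{Li}
J. Li, {\em The first two Betti numbers of the moduli spaces of vector bundles on surfaces}, Comm. Anal. Geom. {\bf 5} (1997) 625--684.

\bibitem{OGrady}
K. G. O'Grady, {\em Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. {\bf 123} (1996) 141--207.

\bibitem{TauStab}
C. H. Taubes, {\em Stability in Yang--Mills theories}, Comm. Math. Phys. {\bf 91} (1983) 235--263.

\bibitem{TauPath}
\bysame, {\em Path-connected Yang--Mills moduli spaces}, J. Differential Geom. {\bf 19} (1984) 337--392.

\bibitem{TauIndef}
\bysame, {\em Self-dual connections on 4-manifolds with indefinite intersection matrix}, J. Differential Geom. {\bf 19} (1984) 517--560.

\bibitem{TauFrame}
\bysame, {\em A framework for Morse theory for the Yang--Mills functional}, Invent. Math. {\bf 94} (1988) 327--402.

\bibitem{TauStable}
\bysame, {\em The stable topology of self-dual moduli spaces}, J. Differential Geom. {\bf 29} (1989) 163--230.

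\bibitem{Tian}
Y. Tian, {\em The Atiyah--Jones conjecture for classical groups and Bott periodicity}, J. Differential Geom. {\bf 44} (1996) 178--199.

\end{thebibliography}
\end{document}
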